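\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\quad$\square$\vspace{2mm}}
\begin{document}

\begin{center}{\Large\bf The area law and large charge fluctuations\\
in Coulomb gases at all temperatures}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}
\noindent We study the net charge of a ball of radius $R$ in the classical
Coulomb gas in $\R^d$ at an arbitrary positive temperature. For $d=3$ we prove
the area law: in every stationary infinite-volume limit, the variance of this
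charge lies between two constant multiples of $R^2$. The argument also covers
$d=2$, and it gives hyperuniformity for $d=4$. For all $d\ge2$ we prove the
Jancovici--Lebowitz--Manificat law, with matching upper and lower bounds, for a
charge excess or deficit between surface order and volume order. These results
come from one estimate of the electric potential, which we obtain by letting a
particle hop as in the Kawasaki dynamics.}

\section{Introduction}

For a Poisson process in $\R^d$, the number of points in a ball of radius $R$
has variance proportional to $R^d$. Let us now give each point a unit electric
charge and immerse the points in a fixed background of the opposite sign. The
resulting system is the Coulomb gas, also called the one-component plasma. Let
$Q_R$ be the net charge of the ball. Screening should confine the fluctuations
of $Q_R$ to a layer around the boundary of the ball, and this leads to two
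classical predictions. The first is the area law
\begin{equation}\label{area}\Var Q_R\asymp R^{d-1},\end{equation}
which Martin and Yalcin \cite{MY} derived under clustering assumptions. The
weaker property $\Var Q_R=o(R^d)$ is called hyperuniformity. The second, due to
Jancovici, Lebowitz and Manificat \cite{JLM}, is
\begin{equation}\label{jlm}
-\log{\mathbb P}(Q_R\ge R^\alpha)\asymp
\begin{cases}R^{2\alpha-d+1},&(d-1)/2<\alpha<d-1,\\
R^{3\alpha-2d+2},&d-1<\alpha<d,\\
R^{2\alpha-d+2},&\alpha>d,\end{cases}
\end{equation}
with the same behavior for a deficit of charge in the first two ranges. See
\cite{Lewin} for a survey of the model.

For the Ginibre ensemble, which is the planar gas at one special temperature,
these predictions can be checked by explicit computation \cite{Shirai,FL}. For
the hierarchical Coulomb gas, the variance was studied by Chatterjee \cite{Ch}
and by Ganguly and Sarkar \cite{GS}, and the law \eqref{jlm} by Nishry and
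Yakir \cite{NY}. For the true interaction at a general temperature, the local
laws of Armstrong and Serfaty \cite{AS} show that $Q_R$ is typically
$O(R^{d-1})$. Lebl\'e \cite{Le1} proved hyperuniformity in the plane, with a
logarithmic gain over the Poisson variance. Thoma \cite{Th1} proved the
probability upper bound in the third range of \eqref{jlm}.

Smooth linear statistics on scale $R$ are known to be $O(1)$ for $d=2$
\cite{LS,BBNY} and $O(R^{d-2})$ for $d\ge3$ \cite{Se}. If the center of the
ball is averaged, such estimates can be summed over dyadic scales. This is
another route to the planar upper bound in \eqref{area}, but it leads only to
$R^2\log R$ for $d=3$ and to $O(R^4)$ for $d=4$. To our knowledge, neither the
area law in three dimensions nor the second range of \eqref{jlm} has been proved
at a general temperature.

The purpose of this paper is to prove both, at every temperature. Our starting
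point is the construction of the Kawasaki dynamics in continuum by Kondratiev,
Lytvynov and R\"ockner \cite{KLR}, see also \cite{Gl}. It rests on the fact that
the hop
$$(x,y,\gamma)\mapsto(y,x,\gamma\setminus x\cup y)$$
changes the measure $\gamma(dx)\,dy\,\mu(d\gamma)$ only by the Boltzmann factor
of the energy difference. In \cite{KLR} this makes the Dirichlet form closable
and identifies the symmetric jump rates. We use it as an a priori estimate. A
hop preserves the total charge, so the identity remains useful for the Coulomb
interaction, however long the hop is. It says that a particle is unlikely to sit
at a much higher potential than is available elsewhere. A maximum principle then
extends this from the particles to all points of the bulk.

The paper is arranged as follows.

In Section~\ref{s2}, we define the Coulomb gas and list our conditions on the
external potential.

In Section~\ref{s3}, we estimate the electric potential. For $d\ge3$, the
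difference of its values at two bulk points has exponential tails, uniformly in
their distance and in the number of particles.

Section~\ref{s4} contains the main results: the area law for $d=2,3$, and the
second range of \eqref{jlm} for all $d\ge2$.

In Section~\ref{s5}, we pass to infinite volume and also treat $d=4$.

Several ingredients have precedents. In the plane, the hop identity appears in
Ameur's work \cite{Am} as a formula for Lagrange polynomials.
Lemma~\ref{count} is an instance of Thoma's isotropic averaging \cite{Th1}.
Maximum principles for Coulomb systems go back to an argument of Lieb, see
\cite{RS}, and are also used in \cite{Th2}. The lower bound on the variance is a
form of Mermin's inequality \cite{Me}. The use of the Fourier transform of a
ball follows Beck \cite{Beck}, and exponential tilting by a linear statistic
follows Johansson \cite{Jo}.

We end with the limits of our results. For the finite gas, we prove \eqref{area}
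after averaging the center of the ball over a ball of the same radius. For
stationary limits this averaging has no effect. Our bounds in \eqref{jlm} hold
for each individual ball. We do not treat the first range of \eqref{jlm}, nor
hyperuniformity for $d\ge5$.

\section{Coulomb gases on configuration spaces}\label{s2}

Let $d\ge2$. We identify a configuration $\gamma\subset\R^d$ with its counting
measure, write $\la f,\gamma\ra:=\sum_{x\in\gamma}f(x)$, and abbreviate
$\gamma\setminus\{x\}$ to $\gamma\setminus x$. The open ball with center $x$ and
radius $R$ is $B(x,R)$. Let $g$ be the Coulomb kernel with $-\Delta g=\delta_0$,
so that $g(x)=-\frac1{2\pi}\log|x|$ for $d=2$ and $g(x)=c_d|x|^{2-d}$ for
$d\ge3$.

Fix $\beta>0$ and $N\ge2$. The Coulomb gas $\mu$ in an external potential $V$ is
the law of $\gamma=\{x_1,\dots,x_N\}$ under the density
$$Z^{-1}e^{-\beta H},\qquad
H(x_1,\dots,x_N):=\sum_{i<j}g(x_i-x_j)+\sum_iV(x_i).$$
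We write $\EE$ for the expectation under $\mu$. The relative energy of a particle
at $x$ and a finite configuration $\omega$ is
$$E(x,\omega):=\sum_{u\in\omega}g(x-u)+V(x).$$
We assume the following conditions, with a constant $M\ge1$.

\begin{description}
\item[(N)] ({\it Neutrality}) We have $V=\zeta-g*m$, where
$\zeta:\R^d\to[0,\infty)$ is continuous, and $m$ is a compactly supported
measurable function with $0\le m\le M$ and $\int m\,dx=N$.
\item[(C)] ({\it Confinement}) $\int e^{-\beta\zeta}\,dx\le MN$.
\item[(L)] ({\it Laplacian bound}) $\Delta V\le M$ in the sense of distributions.
\item[(B)] ({\it Bulk}) $U$ is an open set on which $\zeta=0$ and $m\ge1/M$.
\end{description}

By (N),
\begin{equation}\label{dom}
e^{-\beta H}\le\mathrm{const}\cdot\prod_ie^{-\beta\zeta(x_i)},
\end{equation}
so $Z<\infty$. This is clear for $d\ge3$. For $d=2$ it follows from
$\log(1+|x-y|)\le\log(1+|x|)+\log(1+|y|)$ and
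$(g*m)(x)\le-\frac N{2\pi}\log(1+|x|)+\mathrm{const}$.

The basic example, up to an additive constant, is
\begin{equation}\label{quad}V(x)=|x|^2/(2d).\end{equation}
Here $U$ is the centered ball of volume $N$, $m=\one_U$, and
$\zeta(x)\ge\dist(x,U)^2/(2d)$. Thus all conditions hold with $M$ independent of
$N$. More generally, let $V(x)=N^{2/d}V_0(N^{-1/d}x)$, where $V_0\in C^2(\R^d)$
grows at least quadratically and $\Delta V_0$ is bounded above. Then $m$ is the
rescaled equilibrium measure of $V_0$, and $U$ can be any open subset of its
support on which $\Delta V\ge1/M$.

Below, $c$ and $C$, with or without an index, are positive constants depending
only on $d$, $\beta$ and $M$. We also denote the measure $m(x)\,dx$ by $m$, and we
call $\xi:=\gamma-m$ the net charge.

Fix a smooth radial probability density $\eta$ which is positive on $B(0,1)$ and
zero elsewhere. Put $\eta_T:=T^{-d}\eta(\cdot/T)$ and $g_\eta:=g*\eta$. By Newton's
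theorem, $g-g_\eta$ is non-negative and integrable, vanishes outside $B(0,1)$,
and is at least some $c_0>0$ for $|x|\le1/2$. We define the electric potential
and its smoothed version by
$$\Phi_\omega:=g*(\omega-m)=E(\cdot,\omega)-\zeta,\qquad
\Psi_\omega:=\Phi_\omega*\eta,$$
and we write $\Psi:=\Psi_\gamma$. Then
\begin{equation}\label{newton}
-\Delta\Psi=\xi*\eta,\qquad \Psi_\omega\le\Phi_\omega+C.
\end{equation}
Finally, let $\ell(x):=\frac1{2\pi}\log(1+|x|)$ for $d=2$, and $\ell:=0$ for
$d\ge3$. The function $\ell$ is subadditive, and $-g_\eta\le\ell$.

\section{Estimates of the potential}\label{s3}

We begin with the balance relation for a hop, cf.\ \cite[Section~3]{KLR}.

\begin{lem}\label{hop}
For each measurable $F:\R^d\times\R^d\to[0,\infty]$,
$$\EE\sum_{x\in\gamma}\int F(x,y)\,
e^{\beta[E(x,\gamma\setminus x)-E(y,\gamma\setminus x)]}\,dy
=\EE\sum_{y\in\gamma}\int F(x,y)\,dx.$$
\end{lem}

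\pf Let $\omega=(x_2,\dots,x_N)$, so that $H(x,\omega)=H(\omega)+E(x,\omega)$. By
symmetry and Tonelli's theorem, both sides are equal to
$$\frac NZ\int d\omega\int dx\int dy\;F(x,y)\,
e^{-\beta H(\omega)-\beta E(y,\omega)}.\quad\square$$

Tile $\R^d$ by congruent cubes $Q$ of diameter $1/2$. Put $n_Q:=\gamma(Q)$, and
let $Q^+$ be the closed $1$-neighborhood of $Q$.

\begin{lem}\label{count}
For each cube $Q$,
$$\EE\big[n_Qe^{\beta c_0n_Q}\big]\le C\,\EE\gamma(Q^+)\le C^2.$$
\end{lem}

\pf By (L), the function $V-M|x|^2/(2d)$ is superharmonic, so $V*\eta\le V+M$.
Hence, for $x\in\gamma\cap Q$,
$$\int\eta(y-x)E(y,\gamma\setminus x)\,dy
\le E(x,\gamma\setminus x)-c_0(n_Q-1)+M.$$
Lemma~\ref{hop} with $F(x,y)=\one_Q(x)\eta(y-x)$ and Jensen's inequality give the
first bound. Let $a:=\sup_Q\EE n_Q\in(0,N]$. Since $t\mapsto te^{\beta c_0t}$ is
convex on $[0,\infty)$, the first bound implies $ae^{\beta c_0a}\le Ca$. Thus
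$a\le C$, which gives the second bound.\epf

For $r>0$, let $w$ be the radial $C^1$ function with $w(0)=0$ and
$\Delta w=M^{-1}\one_{B(0,r)}$. It is radially increasing, and
$$w(z)=\frac{|z|^2}{2dM}\quad\text{for }|z|\le r,\qquad
w(z)=\mathrm{const}-qg(z)\quad\text{for }|z|\ge r,$$
where $q:=|B(0,r)|/M>0$. Let
$$U_r:=\{x\in\R^d:\ B(x,r+1)\subset U\}.$$
The next lemma is deterministic. It compares the potential at an arbitrary point
with the potential felt by some particle.

\begin{lem}\label{max}
Let $x\in U_r$. Every $N$-point configuration $\gamma$ contains a point $u$ such
that
$$\Psi(x)\le\Phi_{\gamma\setminus u}(u)-w(u-x)+C_1\gamma(B(u,5)).$$
\end{lem}

\pf Let $G(z):=\Psi(z)-w(z-x)$. The charge $\xi$ has compact support and total
mass zero, so
$$G(z)=\mathrm{const}+qg(z)+O(|z|^{1-d})\qquad\text{as }|z|\to\infty.$$
For $d=2$, $G$ tends to $-\infty$. For $d\ge3$, it approaches its limit at
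infinity strictly from above. In both cases $G$ attains its maximum, and the set
of maximizers is compact.

By (B), $m*\eta\ge1/M$ on $B(x,r)$. Therefore
$$\Delta G=m*\eta-\gamma*\eta-M^{-1}\one_{B(x,r)}\ge0$$
outside the closed $1$-neighborhood of $\gamma$. If no maximizer were in this
neighborhood, the strong maximum principle would make the set of maximizers
open, which is impossible. So there are a maximizer $z_*$ and a point
$u\in\gamma$ with $|u-z_*|\le1$.

Put $n:=\gamma(B(u,5))\ge1$ and $v:=G(z_*)-G$. Then $v\ge0$, $v(z_*)=0$, and
$|\Delta v|\le Cn$ on $B(z_*,2)$. On this ball write $v=v_1+v_2$, where $v_1$ is
harmonic and $v_2$ vanishes on the boundary. We have $|v_2|\le Cn$ and $v_1\ge0$.
Thus $v_1(z_*)\le Cn$, and Harnack's inequality gives $v(u)\le Cn$. Consequently,
$$\Psi(x)=G(x)\le G(z_*)\le\Psi(u)-w(u-x)+Cn.$$
It remains to note that, by \eqref{newton},
$\Psi(u)=\Psi_{\gamma\setminus u}(u)+g_\eta(0)\le\Phi_{\gamma\setminus u}(u)+C$.\epf

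We can now prove the estimate on which the rest of the paper depends.

\begin{theorem}\label{pot}
There is $A=A(d,\beta,M)$ such that, if $r\ge A\sqrt{\log N}$, then for all
$x,y\in U_r$,
$$\EE\exp\big[c\big(|\Psi(x)-\Psi(y)|-\ell(x-y)\big)\big]\le C.$$
In particular,
\begin{equation}\label{L2}
\EE\big(\Psi(x)-\Psi(y)\big)^2\le C\big(1+\ell(x-y)\big)^2.
\end{equation}
\end{theorem}

\pf By Lemma~\ref{max}, $\Psi(x)-\Psi(y)\le X+Y$, where
\begin{align*}
X&:=\max_{u\in\gamma}\big[\Phi_{\gamma\setminus u}(u)-\Psi(y)-\tfrac12w(u-x)\big],\\
Y&:=\max_{u\in\gamma}\big[C_1\gamma(B(u,5))-\tfrac12w(u-x)\big].
\end{align*}

We first estimate $X$, by letting the particle $u$ hop to a point near $y$. Since
$\zeta=0$ on $B(y,1)$,
$$\Psi(y)=g_\eta(y-u)+\int\eta(y'-y)E(y',\gamma\setminus u)\,dy'.$$
Put $b(u):=\exp\big(-\beta[\zeta(u)+g_\eta(y-u)+\frac12w(u-x)]\big)$. By Jensen's
inequality,
$$e^{\beta X}\le\sum_{u\in\gamma}b(u)\int\eta(y'-y)\,
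e^{\beta[E(u,\gamma\setminus u)-E(y',\gamma\setminus u)]}\,dy'.$$
Lemmas~\ref{hop} and \ref{count} now give
$$\EE e^{\beta X}\le\EE\la\eta(\cdot-y),\gamma\ra\int b(u)\,du\le C\int b(u)\,du.$$
We have $-g_\eta(y-u)\le\ell(x-y)+\ell(u-x)$. Moreover, $\ell\le w/4+C$ if $A$ is
large. Indeed, for $d=2$ this is clear on $B(0,r)$, while for $|z|\ge r$,
$$w(z)-w|_{|z|=r}=\frac{r^2}{2M}\log\frac{|z|}r,\qquad
\ell(z)-\ell|_{|z|=r}\le\frac1{2\pi}\log\frac{|z|}r.$$
Splitting the integral at $|u-x|=r$ and using (C), we obtain, for large $A$,
$$\int b(u)\,du\le Ce^{\beta\ell(x-y)}
\bigg(\int e^{-\beta|z|^2/(8dM)}\,dz+MNe^{-\beta r^2/(8dM)}\bigg)
\le Ce^{\beta\ell(x-y)}.$$

Next we estimate $Y$. For $u\in\gamma$, let $Q$ be a most occupied cube among
those which meet $B(u,5)$. Then $n_Q\ge1$, $\gamma(B(u,5))\le Cn_Q$, and
$\dist(x,Q)\le|u-x|+5$. Hence
$$Y\le\max_{Q:\,n_Q\ge1}\big[C_2n_Q-c_2(\dist(x,Q)\wedge r)^2\big]+C.$$
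Let $\theta:=\beta c_0/C_2$. We bound the maximum of the exponentials by their
sum. For the cubes with $\dist(x,Q)\le r$ we use the second bound of
Lemma~\ref{count}, and for the other cubes the first. Since
$\sum_Q\gamma(Q^+)\le CN$, this gives, for large $A$,
$$\EE e^{\theta Y}\le C\sum_Qe^{-\theta c_2\dist(x,Q)^2}
+CNe^{-\theta c_2r^2}\le C.$$

By the Cauchy--Schwarz inequality,
$\EE\exp[c(\Psi(x)-\Psi(y)-\ell(x-y))]\le C$ with $c=(\beta\wedge\theta)/2$.
Exchanging $x$ and $y$ completes the proof.\epf

From now on $r:=A\sqrt{\log N}$, where $A$ is so large that Theorem~\ref{pot}
holds for each of the constants $M$, $2M$ and $4M$.

\section{Charge fluctuations in a ball}\label{s4}

\subsection{The area law}

The following inequality will give the lower bound.

\begin{lem}\label{mermin}
For $\varphi\in C_0^\infty(U)$ and $f\in C_0^\infty(\R^d)$,
$$\big(\EE\la\varphi\,\partial_1f,\gamma\ra\big)^2\le
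\Var\la f,\gamma\ra\cdot\EE\la|\nabla\varphi|^2+\beta M\varphi^2,\gamma\ra.$$
\end{lem}

\pf Replace $g$ by $\tilde g:=g*\eta_\varepsilon$, $\varepsilon\le1$, in the pair
interaction. The bound \eqref{dom} holds uniformly in $\varepsilon$. By dominated
convergence, it suffices to prove the inequality for the modified gas. On $U$ we
have $V=-g*m$, so $V\in W^{2,p}_{\mathrm{loc}}(U)$ for all $p<\infty$. This
justifies the integrations by parts below.

Let $\partial_{j,k}$ be the derivative in the $k$-th coordinate of $x_j$, and put
$$I_k:=\sum_j\big[\partial_k\varphi(x_j)-\beta\varphi(x_j)\partial_{j,k}H\big].$$
Integration by parts gives $\EE[GI_k]=-\EE\sum_j\varphi(x_j)\partial_{j,k}G$. In
particular, $\EE I_k=0$ and
$\EE[\la f,\gamma\ra I_1]=-\EE\la\varphi\,\partial_1f,\gamma\ra$. Taking $G=I_k$ and
integrating by parts once more,
$$\EE I_k^2=\EE\la(\partial_k\varphi)^2,\gamma\ra
+\beta\,\EE\sum_{i,j}\varphi(x_i)\varphi(x_j)\partial_{i,k}\partial_{j,k}H.$$
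After summation over $k$, the last sum becomes
$$\sum_j\varphi(x_j)^2\Delta V(x_j)
+\sum_{i<j}(\varphi(x_i)-\varphi(x_j))^2\Delta\tilde g(x_i-x_j)
\le M\la\varphi^2,\gamma\ra,$$
because $\Delta\tilde g\le0$. The Cauchy--Schwarz inequality finishes the
proof.\epf

Let $\chi_R:=\one_{B(0,R)}$ and $\hat f(p):=\int e^{-ip\cdot x}f(x)\,dx$. The
standard bound for Bessel functions gives
\begin{equation}\label{bessel}
|\hat\chi_R(p)|^2\le CR^{d-1}|p|^{-d-1},\qquad p\ne0.
\end{equation}

\begin{theorem}\label{tarea}
Let $d\in\{2,3\}$. There is $R_0=R_0(d,\beta,M)$ such that, if $R\ge R_0$ and
$B(x_0,4R)\subset U_r$, then, with $B:=B(x_0,R)$,
$$cR^{d-1}\le\frac1{|B|}\int_B\Var\gamma(B(y,R))\,dy
\le\frac1{|B|}\int_B\EE\,\xi(B(y,R))^2\,dy\le CR^{d-1}.$$
\end{theorem}

\pf The middle inequality is evident. Put
$$k_R:=\chi_R-\chi_R*\eta*\eta,\qquad J_R:=-\Delta(\chi_R*\eta).$$
Both functions vanish outside $B(0,R+2)$. Also $\int J_R\,dx=0$ and
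$\|J_R\|_{L^1}\le CR^{d-1}$. By \eqref{newton},
\begin{equation}\label{split}
\xi(B(y,R))=(\xi*k_R)(y)+(\Psi*J_R)(y).
\end{equation}

1) We first bound the contribution of $\xi*k_R$. For $y\in B$, we may replace
$\xi$ by its restriction $\xi'$ to $B(x_0,3R)$. Since
$|1-\hat\eta(p)^2|\le C(|p|^2\wedge1)$ and $d\le3$, \eqref{bessel} yields
$$|\hat k_R(p)|^2\le CR^{d-1}(1+|p|^2)^{-(d+1)/2}.$$
The function $(1+|p|^2)^{-(d+1)/2}$ is a constant multiple of the Fourier
transform of $e^{-|x|}$. Hence, by Plancherel's theorem,
$$\int_B(\xi*k_R)^2\,dy\le CR^{d-1}\iint e^{-|x-x'|}\,\xi'(dx)\,\xi'(dx').$$
By Lemma~\ref{count}, $\EE[(n_Q+1)(n_{Q'}+1)]\le C$ for all cubes $Q,Q'$. So the
double integral has expectation at most $CR^d$, as required.

2) We turn to $\Psi*J_R$. Let $\sigma$ be a $1/R$-Lipschitz function with values
in $[0,1]$, equal to $1$ on $B(x_0,3R)$ and to $0$ outside $B(x_0,4R)$. Put
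$\Theta:=\sigma\cdot(\Psi-\Psi(x_0))$. Then $\Psi*J_R=\Theta*J_R$ on $B$, and by
\eqref{bessel},
$$|\hat J_R(p)|^2\le CR^{d-1}|p|^{3-d}|\hat\eta(p)|^2.$$
For $d=3$, the right hand side is at most $CR^2$. Thus, by \eqref{L2},
$$\EE\int_B(\Psi*J_R)^2\,dy\le CR^2\,\EE\int\Theta^2\,dx\le CR^2\cdot R^3.$$

For $d=2$, we have
$$|\hat J_R(p)|^2\le CR\,(|p|\wedge1)
\le CR\int_{|z|\ge1}|e^{ip\cdot z}-1|^2\,\frac{dz}{|z|^3},$$
and therefore
\begin{equation}\label{planar}
\int_B(\Psi*J_R)^2\,dy\le
CR\int_{|z|\ge1}\int\big(\Theta(x+z)-\Theta(x)\big)^2\,dx\,\frac{dz}{|z|^3}.
\end{equation}
The inner integrand vanishes unless $x$ or $x+z$ lies in $B(x_0,4R)$. If both do,
we write
\begin{align*}
\Theta(x+z)-\Theta(x)={}&\sigma(x+z)\big(\Psi(x+z)-\Psi(x)\big)\\
&+\big(\sigma(x+z)-\sigma(x)\big)\big(\Psi(x)-\Psi(x_0)\big).
\end{align*}
If only one does, the increment is a single term of the second type, with $\Psi$
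evaluated at that point. By \eqref{L2}, the second moment of the increment is at
most
$$C\log^2(2+|z|)+C\big(1\wedge|z|/R\big)^2\log^2(2+R)\le C\log^2(2+|z|),$$
where we used that $t/\log(2+t)$ is increasing. So the right hand side of
\eqref{planar} has expectation at most $CR\cdot R^2$. Together with
\eqref{split} and 1), this proves the upper bound.

3) For the lower bound, put $\bar\rho(x):=|B|^{-1}\EE\gamma(B(x_0+x,R))$. This is
a continuous function. Let $|x|=R$ and $z:=x_0+x$. Since
$\chi_{R-4}\le\chi_{R-2}*\eta*\eta\le\chi_R$, we get from (B) and \eqref{L2}
$$|B|\bar\rho(x)\ge m(B(z,R-4))-\EE|(\Psi*J_{R-2})(z)|\ge cR^d-CR^{d-1}\log R.$$
Thus $\bar\rho\ge c$ on the sphere $|x|=R$, provided $R_0$ is large.

Fix $\psi_0\in C_0^\infty((-1,1))$ with $\psi_0(0)=1$, and put
$\varphi(x):=-\psi_0(|x|-R)\,x^1/R$, where $x^1$ is the first coordinate of $x$.
Put also $f:=\chi_R*\eta_\varepsilon$. We apply Lemma~\ref{mermin} to
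$\varphi(\cdot-y)$ and $f(\cdot-y)$. By Lemma~\ref{count}, the last factor in that
lemma is at most $CR^{d-1}$. Averaging over $y\in B$, we obtain
$$\bigg(\int\varphi\,\partial_1f\,\bar\rho\,dx\bigg)^2\le
CR^{d-1}\,\frac1{|B|}\int_B\Var\la f(\cdot-y),\gamma\ra\,dy.$$
As $\varepsilon\to0$, the integral on the left tends to
$\int_{|x|=R}(x^1/R)^2\bar\rho\,dS\ge cR^{d-1}$. The variances on the right tend
boundedly to $\Var\gamma(B(y,R))$. The lower bound follows.\epf

\subsection{Large charge fluctuations}

Here $d\ge2$ is arbitrary, and the center of the ball is not averaged. We shall
use the fact that an exponential tilt of $\mu$ is again a Coulomb gas, with a
different background.

Fix a smooth non-increasing function $\psi$ on $\R$ with $\psi=1$ on
$(-\infty,-1]$, $\psi=0$ on $[1,\infty)$, and $\psi'\le-1/4$ on $[-1/2,1/2]$.
Assume that $B(x_0,4R)\subset U_r$. For $4\le h\le R/10$, $s\in\{-2,0,2\}$ and
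$\tau>0$, define
$$f_0(x):=\tau h^2\psi\Big(\frac{|x-x_0|-R}h-s\Big),\qquad f:=f_0*\eta.$$
Then $|\Delta f_0|\le C\tau$. We take $\tau\le\tau_0$, where
$\tau_0=\tau_0(d,M)$ is so small that $|\Delta f|\le1/(2M)$. For $|t|\le1$, put
$$\Lambda(t):=\log\EE e^{t\beta\la f,\xi\ra},\qquad
\mu_t:=e^{t\beta\la f,\xi\ra-\Lambda(t)}\mu,\qquad m_t:=m-t\Delta f,$$
and let $\EE_t$ denote the expectation under $\mu_t$. The measure $\mu_t$ is the
Coulomb gas in the potential $V-tf=\zeta-g*m_t$. It satisfies (N), (C), (L) and
(B) with the same $\zeta$ and $U$, and with $2M$ in place of $M$.

\begin{lem}\label{tilt}
Let $W:=C_3(\tau^2h^3+\tau h\log h)R^{d-1}$ with $C_3$ sufficiently large. Then
$\EE_t|\la f,\xi\ra|\le W$ and $|\Lambda(t)|\le\beta W$ for all $|t|\le1$.
\end{lem}

\pf Let $\Psi^t:=g_\eta*(\gamma-m_t)$. Then
$$\la f,\xi\ra=\la f,\gamma-m_t\ra+t\int|\nabla f|^2\,dx
=-\int\Psi^t\Delta f_0\,dx+t\int|\nabla f|^2\,dx.$$
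The last integral is at most $C\tau^2h^3R^{d-1}$. Let $\pi(x)$ be the radial
projection of $x$ onto $\partial B(x_0,R)$. The function $f_0$ is radial, so
$\Delta f_0$ has integral zero along each ray from $x_0$ with respect to the
radial volume element. Hence
$$\int\Psi^t\Delta f_0\,dx=\int\big(\Psi^t(x)-\Psi^t(\pi(x))\big)\Delta f_0(x)\,dx.$$
On the support of $\Delta f_0$ we have $|x-\pi(x)|\le3h$, and
$\|\Delta f_0\|_{L^1}\le C\tau hR^{d-1}$. The first claim now follows from
\eqref{L2} applied to $\mu_t$. The second follows from $\Lambda(0)=0$ and
$\Lambda'(t)=\beta\,\EE_t\la f,\xi\ra$.\epf

\begin{theorem}\label{tjlm}
Let $d\ge2$. There are $K,\kappa>0$, depending only on $d$, $\beta$ and $M$, with
the following property. If $B(x_0,4R)\subset U_r$ and
$KR^{d-1}\le D\le\kappa R^d$, then, for either choice of the sign,
$$\exp\Big(-C\frac{D^3}{R^{2d-2}}\Big)\le
\mu\big(\pm\xi(B(x_0,R))\ge D\big)\le\exp\Big(-c\frac{D^3}{R^{2d-2}}\Big).$$
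\end{theorem}

Taking $D=R^\alpha$, we obtain the second line of \eqref{jlm}.\vspace{2mm}

\pf Write $B:=B(x_0,R)$. In both parts of the proof, $h$ is a constant multiple
of $D/R^{d-1}$. Thus $h^3R^{d-1}\asymp D^3/R^{2d-2}$. By the choice of $K$ and
$\kappa$, we may assume that $h$ is as large as we wish and that $h\le R/10$.

1) We prove the upper bound. The shell $R-4h\le|x-x_0|\le R+4h$ has $m$-measure at
most $C_4hR^{d-1}$. Put $h:=D/(2C_4R^{d-1})$. Note that $0\le f\le\tau h^2$.

For $s=2$, we have $f=\tau h^2$ on $B$ and $f=0$ outside $B(x_0,R+4h)$. So
$\xi(B)\ge D$ implies
$$\la f,\xi\ra\ge\tau h^2\big(\gamma(B)-m(B(x_0,R+4h))\big)\ge C_4\tau h^3R^{d-1}.$$
For $s=-2$, we have $f=\tau h^2$ on $B(x_0,R-4h)$ and $f=0$ outside $B$. So
$\xi(B)\le-D$ implies
$$-\la f,\xi\ra\ge\tau h^2\big(m(B(x_0,R-4h))-\gamma(B)\big)\ge C_4\tau h^3R^{d-1}.$$
Take $\tau:=\tau_0\wedge(C_4/(4C_3))$. For large $h$ we then have
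$W\le\frac12C_4\tau h^3R^{d-1}$. By Markov's inequality and Lemma~\ref{tilt} with
$t=\pm1$, each of the two events has probability at most
$\exp(-\frac12\beta C_4\tau h^3R^{d-1})$.

2) We prove the lower bound. Take $s=0$ and $\tau=\tau_0$. Let $x\in\partial B$
and $|z|\le1$. The vector $-\nabla f_0(x-z)$ has length at least $\tau h/4$, and it
makes an angle of at most $\pi/3$ with the outer normal at $x$. Hence
$\partial_nf\le-\tau h/8$ on $\partial B$, and
$$\pm\big(m_{\pm1}(B)-m(B)\big)=-\int_{\partial B}\partial_nf\,dS
\ge\tfrac18\tau h|\partial B|.$$
Choose $h$ so that the right hand side equals $2D$, and let
${\cal A}:=\{\pm\xi(B)\ge D\}$. Outside ${\cal A}$ we have
$\mp(\gamma(B)-m_{\pm1}(B))\ge D$. Part 1), applied to the gas $\mu_{\pm1}$, shows
that $\mu_{\pm1}({\cal A})\ge1/2$ if $K$ is large and $\kappa$ is small. We now apply
Jensen's inequality to $\mu_{\pm1}(\,\cdot\mid{\cal A})$ and use Lemma~\ref{tilt}:
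$$\mu({\cal A})=e^{\Lambda(\pm1)}\,
\EE_{\pm1}\big[\one_{\cal A}e^{\mp\beta\la f,\xi\ra}\big]
\ge\tfrac12e^{-3\beta W}.$$
Since $W\le CD^3/R^{2d-2}$ and $D^3/R^{2d-2}\ge1$, the theorem is proved.\epf

\section{Infinite-volume limits}\label{s5}

In this section $V$ is given by \eqref{quad}, so that $m=1$ on $U$. Let $y_N$ be
a random point, independent of $\gamma$, such that for each $T>0$,
$${\mathbb P}\big(B(y_N,T)\subset U_r\big)\to1\qquad\text{as }N\to\infty.$$
By Lemma~\ref{count}, the laws of the shifted configurations $\gamma-y_N$ are
tight in the vague topology. Moreover, the number of their points in a fixed
bounded set has all moments bounded uniformly in $N$. If $y_N$ is uniform in $U$,
every limit point is stationary, because $U$ is a ball of growing radius. One
may also take $y_N=0$; see \cite{Le2} for the stationarity of limits without
averaging in the plane.

\begin{theorem}\label{tinf}
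Let $\beta>0$, and let $\nu$ be a stationary limit point of the laws of
$\gamma-y_N$.

{\rm1)} If $d\in\{2,3\}$, then for all $R\ge R_0$,
$$cR^{d-1}\le\Var_\nu\gamma(B(0,R))\le CR^{d-1}.$$

{\rm2)} If $d=4$, then $\Var_\nu\gamma(B(0,R))=o(R^4)$ as $R\to\infty$.
\end{theorem}

\pf 1) By stationarity, a given sphere contains no point $\nu$-a.s. Hence, along
the subsequence defining $\nu$, the first two moments of $\gamma(B(y_N+y,R))$
converge, boundedly in $y$, to those of $\gamma(B(0,R))$ under $\nu$. Apply
Theorem~\ref{tarea} conditionally on $y_N$, with $x_0=y_N$. The event
$B(y_N,4R)\not\subset U_r$ contributes $o(1)$. The upper bound passes to the
limit. So does the lower bound, since a variance is at least the expectation of
the conditional variance.

2) Let $S$ be the Bartlett spectral measure of $\nu$, see
\cite[Chapter~8]{DVJ}. It is translation bounded, and
$\Var_\nu\la f,\gamma\ra=\int|\hat f|^2\,dS$ for bounded measurable $f$ with
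compact support.

For $T>1$, put $f_T:=g*(\eta-\eta_T)$. By Newton's theorem, this smooth function
vanishes outside $B(0,T)$. By \eqref{newton},
$$\la(f_T*\eta)(\cdot-y_N),\xi\ra=\int(\eta-\eta_T)(x-y_N)\,\Psi(x)\,dx.$$
The right hand side is an average of differences of $\Psi$. By \eqref{L2}, its
second moment is at most $C$ whenever $B(y_N,T)\subset U_r$. Passing to the
limit, we get
$$\int|\hat f_T|^2|\hat\eta|^2\,dS\le C\qquad\text{for all }T>1.$$
Here $\hat f_T(p)=(\hat\eta(p)-\hat\eta(Tp))/|p|^2$ for $p\ne0$, and
$\hat f_T(0)=c(T^2-1)$. Also $\hat\eta(p)\ge1/2$ for $|p|\le1$. Letting
$T\to\infty$ and using Fatou's lemma, we find
$$S(\{0\})=0,\qquad\int_{0<|p|\le1}|p|^{-4}\,S(dp)<\infty.$$
By \eqref{bessel}, for $d=4$,
$$R^{-4}|\hat\chi_R(p)|^2\le C|p|^{-4}\big(1\wedge(R|p|)^{-1}\big),$$
where for $R|p|\le1$ we used $|\hat\chi_R|\le CR^4$. The integral of the right
hand side over $0<|p|\le1$ tends to zero by dominated convergence. Its integral
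over $|p|>1$ is $O(1/R)$, because $S$ is translation bounded. Hence
$R^{-4}\int|\hat\chi_R|^2\,dS\to0$.\epf

\end{document}
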